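# Moderate Deviation Property of Free Energy in the $p$-Body Sherrington–Kirkpatrick Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lower tail of $\log Z$ is evaluated at finite size $N$ in the Ising $p$-body Sherrington–Kirkpatrick model, for every $p\ge3$ and every positive temperature in the spin-glass phase. We prove that the probability of a fall by $x$ below the mean decays doubly exponentially in $x$ up to $x$ of order $\log N$. Beyond this scale the tail is Gaussian, with an explicit variance of order $N^{2-p}$. For $1\le x=o(N)$, the Gaussian rate is asymptotically exact if and only if $x/\log N\to\infty$. We also determine the order of the finite-size correction to the cumulant generating function for replica numbers $-N^{p-1}\le n\le-1$. No replica ansatz is used.

**Keywords:** $p$-body Sherrington–Kirkpatrick model, moderate deviations, negative replica number

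## 1. Introduction

The replica method extracts the free energy of a disordered system from the moments of its partition function $Z$. For $N$ spins, these moments define the cumulant generating function
$$\phi_N(n)=\frac1{nN}\log \mathbb E Z^n,\qquad \phi_N(0)=\frac1N\mathbb E\log Z .$$
If $\phi$ denotes its limit, the Legendre transform of $n\phi(n)$ is the candidate rate function of $N^{-1}\log Z$ at speed $N$.

Nakajima and Hukushima [1] evaluated $\phi$ by a replica ansatz in the one-step replica symmetry breaking (1RSB) phase of the $p$-body model. They found that $\phi(n)=\phi(0)$ for all $n$ below a positive number $n_m$. The rate function therefore starts linearly above the typical value and is infinite below it. An infinite rate says only that a probability is smaller than exponential, and it gives no information on deviations of size $o(N)$. We resolve this side of the distribution by studying
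$$S_N(x)=-\log\Pr(\log Z\le \mathbb E\log Z-x).$$

For positive $n$, the limit $\phi$ is treated rigorously in refs. [2, 3], and the linear onset of the rate is derived in ref. [4]. For negative $n$, the constancy of $\phi$ was conjectured in ref. [5]. W.-K. Chen [6] proved a quantitative form of it for $p=2$. His approach, like the inequality of Paouris and Valettas [7], controls the lower tail by the variance of $\log Z$, for which see refs. [8, 9]. In the spin-glass phase this variance does not tend to zero, so such a bound gives at best $S_N(x)\ge cx^2$. For spherical models, Huang and Sellke [10] showed that macroscopic lower deviations of the ground state have speed at least $N^2$. At high temperature and $p\ge3$, refs. [11, 12] prove a central limit theorem for $\log Z$ with variance of order $N^{2-p}$, and ref. [12] traces it to the sum of the squared couplings.

We show that in the spin-glass phase this small Gaussian term is hidden by fluctuations of order one, but governs the lower tail once $x\gg\log N$. The main device is to apply Gaussian convexity inequalities to a smoothed version of $\log Z$. The smoothing costs an additive error $y$ and reduces the variance to $O(e^{-cy}+N^{2-p})$.

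The model and the results are stated in §2. The smoothed free energy is constructed in §3. The doubly exponential regime is treated in §4, and the Gaussian rate is calculated in §5. Section 6 summarizes the results and what remains open. Two proofs are placed in the Appendices.

## 2. Model and Results

Fix $p\ge3$ and put $M=\binom Np$. Let $J=(J_I)\in\mathbb R^M$ be a standard Gaussian vector indexed by the $p$-subsets of $\{1,\dots,N\}$. For $\sigma\in\{\pm1\}^N$, let $\hat\sigma=(\prod_{i\in I}\sigma_i)_I$. The Hamiltonian of ref. [1] is
$$H(\sigma)=-\sqrt{\frac{p!}{2N^{p-1}}}\;J\cdot\hat\sigma .$$
We write
$$X(\sigma)=-\beta H(\sigma)=aJ\cdot\hat\sigma,\qquad F(J)=\log Z=\log\sum_\sigma e^{X(\sigma)},\qquad D=a^2M .$$
Thus $D\le\beta^2N/2$ and $D\sim\beta^2N/2$. The Gibbs measure is $G_J$, and $\langle\cdot\rangle$ denotes the average over independent Gibbs samples. Positive constants $c,C$ depend only on $p$, $\beta$ and other fixed parameters, and they may change between lines. The size $N$ is always large.

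The limit $f(\beta)=\lim\phi_N(0)$ is given by the Parisi formula. It is convex and differentiable, with $f'(\beta)=\frac\beta2(1-\int q^p\,d\mu_\beta)$, where $\mu_\beta$ is the Parisi measure [13]. There is $\beta_c\in(0,\infty)$ such that $f(\beta)=\log2+\beta^2/4$ exactly when $\beta\le\beta_c$; see, for example, ref. [14]. This is the value of the Parisi functional at $\delta_0$, so $\mu_\beta\neq\delta_0$ for $\beta>\beta_c$. Hence
$$f'(\beta)>0\quad(\beta>0),\qquad f'(\beta)<\beta/2\quad(\beta>\beta_c).\tag{2.1}$$
We need nothing further about $\mu_\beta$, so both the 1RSB phase and the Gardner phase [14] are covered. Define
$$v_N=\frac{p!}{2}\,\beta^2f'(\beta)^2\,N^{2-p}.$$

**Theorem 1.** *Let $p\ge3$ and $\beta>\beta_c$. There are constants $c,C$ with the following properties.*

*(i) For $C\le x\le cN$,*
$$\min\{e^{cx},\,c\,x^2N^{p-2}\}\le S_N(x)\le\min\{e^{Cx},\,C\,x^2N^{p-2}\}.$$

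*(ii) For every sequence $x=x_N$ with $2C\log N\le x=o(N)$,*
$$(1-o(1))\frac{(x-C\log N)^2}{2v_N}\le S_N(x)\le(1+o(1))\frac{(x-c\log N)^2}{2v_N}.$$

*(iii) For every sequence with $1\le x=o(N)$,*
$$S_N(x)\sim\frac{x^2}{2v_N}\quad\text{if and only if}\quad\frac{x}{\log N}\to\infty .$$
*The "if" part holds for every $\beta>0$.*

**Theorem 2.** *Let $p\ge3$ and $\beta>\beta_c$. For $1\le t\le N^{p-1}$,*
$$c\left(\frac{\log(1+t)}N+\frac t{N^{p-1}}\right)\le\phi_N(0)-\phi_N(-t)\le C\left(\frac{\log(1+t)}N+\frac t{N^{p-1}}\right).$$
*If $N^{p-2}\log N\ll t\ll N^{p-1}$, then $\phi_N(0)-\phi_N(-t)\sim tv_N/(2N)$.*

We now collect the facts used in the proofs.

*Symmetry.* The law of $J$ and the function $F$ are invariant under permutations of the sites. They are also invariant under the gauge transformations $J_I\mapsto\hat\sigma_IJ_I$. In particular, $\mathbb EG_J(\sigma)=2^{-N}$.

*Covariance.* Put $R(\sigma,\tau)=\sigma\cdot\tau/N$ and $\xi(\sigma,\tau)=\hat\sigma\cdot\hat\tau/M$. Then $\xi$ is a function of $R$, and $\mathbb EX(\sigma)X(\tau)=D\xi$. If at most $N$ signs have sum $\Sigma$, their $j$th power sum has modulus at most $(|\Sigma|+\sqrt N)^j$. By Newton's identities and induction, their elementary symmetric polynomials satisfy
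$$|e_k|\le(|\Sigma|+\sqrt N)^k.\tag{2.2}$$
This gives the first of the following bounds, and expanding $R^p$ gives the second:
$$|\xi|\le C(|R|+N^{-1/2})^p,\qquad|\xi-R^p|\le C/N.\tag{2.3}$$

*Derivatives.* The function $F$ is convex and $\sqrt D$-Lipschitz. With $\xi_{kl}=\xi(\sigma^k,\sigma^l)$,
$$\nabla F=a\langle\hat\sigma\rangle,\qquad|\nabla F|^2=D\langle\xi_{12}\rangle,\qquad\Delta F=D(1-\langle\xi_{12}\rangle).\tag{2.4}$$
The convex function $\lambda\mapsto F(\lambda J)$ has zero derivative at $0$, so it is nondecreasing for $\lambda\ge0$. Thus $U=J\cdot\nabla F=\langle X\rangle$ is nonnegative. Integration by parts gives $\mathbb EU=\mathbb E\Delta F\le D$.

By convexity, $\mathbb EU/N\to\beta f'(\beta)$. Bounding the derivative by difference quotients and using Gaussian concentration, we also have, for fixed $\lambda,\epsilon>0$,
$$\Pr\big(|N^{-1}\partial_\lambda F(\lambda J)-\beta f'(\lambda\beta)|>\epsilon\big)\le Ce^{-cN}.\tag{2.5}$$

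*Gaussian inequalities.* Let $\gamma$ be a standard Gaussian measure, and let $\Phi$ be the standard normal distribution function.

- **(G1)** Suppose that a probability measure $\nu$ has a log-concave density with respect to $\gamma$, and has barycenter $z_\nu$. Then $\int g\,d\nu\le\int g(z+z_\nu)\,d\gamma(z)$ for convex $g$ (Hargé [15]). Also, $\nu(g\ge\int g\,d\nu+u)\le e^{-u^2/2\ell^2}$ for $\ell$-Lipschitz $g$ and $u\ge0$ [16].
- **(G2)** If $Y$ is convex, then $u\mapsto\Phi^{-1}(\gamma(Y\le u))$ is concave (Ehrhard [17]).

## 3. Perturbation with Respect to the Disorder

Let $J^\rho=\rho J+\sqrt{1-\rho^2}\,W$, where $W$ is an independent copy of $J$. Let $\langle\cdot\rangle_\rho$ denote the average over independent samples $\sigma\sim G_J$ and $\tau\sim G_{J^\rho}$, and write $R=R(\sigma,\tau)$.

**Proposition 1.** *For $p\ge3$, $\beta>0$ and $0\le\rho\le1$,*
$$\mathbb E\langle R^{4p}\rangle_\rho\le C\big(N^{-2p}+e^{-cN(1-\rho)}\big).$$

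Appendix A contains the proof. The link between such estimates and variances goes back to ref. [8]. Here we use it at the third derivative, which isolates the contribution of $|J|^2$. Put
$$F_2=\frac{\mathbb EU}{2M}\,(|J|^2-M).$$
Then $\mathbb EF_2^2=(\mathbb EU)^2/2M\sim v_N$, and $F_2/\sqrt{v_N}$ converges in law to a standard Gaussian.

**Proposition 2.** *Let $\beta>0$ and $0\le y<D/2$, and set $\rho=(1-2y/D)^{1/2}$. The function $Y(J)=\mathbb E_WF(J^\rho)$ is convex and has mean $\mathbb EF$. It satisfies $F\ge Y-y$ everywhere, and*
$$\mathbb E\big(Y-\mathbb EF-\rho^2F_2\big)^2\le C\big(N^{3-3p/2}+e^{-cy}\big).\tag{3.1}$$
*In particular, $\operatorname{Var}Y\le C(N^{2-p}+e^{-cy})$.*

*Proof.* The convexity and the mean are immediate. By Jensen's inequality and the monotonicity of $\lambda\mapsto F(\lambda J)$,
$$Y(J)\le\log\mathbb E_We^{F(J^\rho)}=F(\rho J)+\tfrac D2(1-\rho^2)\le F(J)+y .$$

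Expand $F=\mathbb EF+\sum_{k\ge1}F_k$ in Hermite polynomials, with $F_k$ of degree $k$. A gauge transformation at one site shows that $\mathbb E[FJ_I]=0$, and that $\mathbb E[FJ_IJ_{I'}]=0$ for $I\ne I'$. By permutation symmetry, $\mathbb E[F(J_I^2-1)]=\mathbb E\Delta F/M$. Thus $F_1=0$, and the term of degree two is the $F_2$ defined above. Since $Y=\mathbb EF+\sum_k\rho^kF_k$, the left side of (3.1) equals $\Psi(\rho^2)$, where
$$\Psi(u)=\sum_{k\ge3}u^k\,\mathbb EF_k^2 .$$

The function $\Psi(u)$ differs from $\mathbb E[F(J)F(J^u)]$ by a quadratic polynomial. Moreover, $\nabla^3F=a^3\langle(\hat\sigma-\langle\hat\sigma\rangle)^{\otimes3}\rangle$. Therefore
$$\Psi'''(u)=\mathbb E\big[\nabla^3F(J)\cdot\nabla^3F(J^u)\big]=D^3\,\mathbb E\langle\bar\xi^{\,3}\rangle_u,\qquad\bar\xi=\frac{(\hat\sigma-\langle\hat\sigma\rangle_u)\cdot(\hat\tau-\langle\hat\tau\rangle_u)}M .$$
The variable $\bar\xi$ is a signed sum of four conditional averages of $\xi(\sigma,\tau)$. Hence $\langle|\bar\xi|^3\rangle_u\le64\langle|\xi|^3\rangle_u$. By (2.3), Hölder's inequality and Proposition 1,
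$$\Psi'''(u)\le CN^3\big(N^{-3p/2}+e^{-cN(1-u)}\big).$$
Since $\Psi(0)=\Psi'(0)=\Psi''(0)=0$, three integrations give $\Psi(u)\le C(N^{3-3p/2}+e^{-cN(1-u)})$. Finally, $N(1-\rho^2)\ge4y/\beta^2$. ∎

Taking $y=0$ gives $\operatorname{Var}F\le C$.

## 4. Connection between Doubly Exponential and Gaussian Regimes

If $Y$ is convex and $\operatorname{Var}Y\le\varsigma^2$, then
$$\Pr(Y\le\mathbb EY-u)\le2e^{-cu^2/\varsigma^2}\qquad(u\ge0).\tag{4.1}$$
This is the inequality of ref. [7], and we recall its proof. Let $h(u)=\Phi^{-1}(\Pr(Y\le\mathbb EY+u))$ and $z_0=\Phi^{-1}(3/4)$. Chebyshev's inequality gives $h(2\varsigma)\ge z_0$ and $h(-2\varsigma)\le-z_0$. By (G2), $h(-u)\le-z_0u/2\varsigma$ for $u\ge2\varsigma$. For smaller $u$, (4.1) is trivial if $c$ is small.

Apply (4.1) to the function of Proposition 2 with $y=u=x/2$. We obtain
$$S_N(x)\ge\frac{c\,x^2}{N^{2-p}+e^{-cx}}-\log2\qquad(0<x<D).\tag{4.2}$$
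This proves the lower bound in Theorem 1(i).

For the opposite bound we use negative moments. Define
$$\Lambda(t)=\log\mathbb Ee^{-t(F-\mathbb EF)}=tN\big(\phi_N(0)-\phi_N(-t)\big)\ge0 .$$
Integration of (4.1) gives $\mathbb Ee^{-t(Y-\mathbb EY)}\le Ce^{Ct^2\varsigma^2}$. Proposition 2 therefore yields
$$\Lambda(t)\le ty+C+Ct^2(N^{2-p}+e^{-cy}).$$
Choosing $e^{-cy}=1/(2+t)$, we find
$$\Lambda(t)\le C(1+t)\log(2+t)+Ct^2N^{2-p}\qquad(0\le t\le N^p).\tag{4.3}$$
In the spin-glass phase, the term $t\log t$ is really present.

**Proposition 3.** *If $\beta>\beta_c$, then $\Lambda''(t)\ge c/(1+t)$ for $0\le t\le N^{1/10}$.*

This is proved in Appendix B. Since $\Lambda(0)=\Lambda'(0)=0$, there is $c_1>0$ such that
$$\Lambda(t)\ge c_1t\log(1+t)\qquad(0\le t\le N^{1/10}).\tag{4.4}$$

Let $1\le t\le N^{1/10}$ and $\Xi=e^{-t(F-\mathbb EF)}$. By the Paley–Zygmund inequality,
$$\Pr(\Xi\ge\tfrac12\mathbb E\Xi)\ge\tfrac14e^{2\Lambda(t)-\Lambda(2t)}\ge\tfrac14e^{-\Lambda(2t)}.$$
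On this event, (4.4) gives $F-\mathbb EF\le1-c_1\log t$. By (4.3), it follows that
$$S_N(c_1\log t-1)\le Ct\log(2+t).$$
Put $\kappa=c_1/20$ and take $t=e^{(x+1)/c_1}$. We conclude that
$$S_N(x)\le e^{Cx}\quad(1\le x\le\kappa\log N),\qquad S_N(\kappa\log N)\le N^{1/4}.\tag{4.5}$$

## 5. Calculation of Rate Function

We first sharpen (4.2), for any $\beta>0$. In Proposition 2, take $y=A\log N$ with a large constant $A$. Then $\rho\to1$, and the right side of (3.1) is $o(v_N)$, because $3-3p/2<2-p$. Hence $(Y-\mathbb EF)/\sqrt{v_N}$ is asymptotically standard Gaussian. The functions
$$h_N(z)=\Phi^{-1}\big(\Pr(Y\le\mathbb EF+z\sqrt{v_N})\big)$$
thus satisfy $h_N(0)\to0$ and $h_N(-1)\to-1$. They are concave by (G2). So, uniformly in $z\ge1$,
$$h_N(-z)\le h_N(-1)+(z-1)\big(h_N(-1)-h_N(0)\big)=-(1-o(1))z .$$
Using $F\ge Y-y$ and $\Phi(-z)\le e^{-z^2/2}$, we obtain
$$S_N(x)\ge(1-o(1))\frac{(x-A\log N)^2}{2v_N}\qquad\text{uniformly in }x\ge A\log N+1.\tag{5.1}$$

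This rate is attained by shrinking all couplings by a common factor.

**Proposition 4.** *Let $\beta>0$, and let $b=b_N\in\mathbb R$ satisfy $S_N(b)\le N^{1/4}$. Then $S_N(b+u)\le Cu^2N^{p-2}$ for $1\le u\le cN$. If $1\le u=o(N)$, then $S_N(b+u)\le(1+o(1))u^2/2v_N$.*

*Proof.* Fix $\lambda\in[\frac12,1)$ and $0<e_0<\beta f'(\lambda\beta)$. Let $\mathcal A$ be the set of $J$ such that
$$F(J)\le\mathbb EF-b,\qquad\partial_\lambda F(\lambda J)\ge e_0N,\qquad|J|^2\ge M-N^{1/4}\sqrt M .$$
The second condition fails with probability at most $Ce^{-cN}$, by (2.5). The third fails with probability at most $e^{-\sqrt N/4}$, by the Chernoff bound for a chi-square variable. Hence $\gamma(\mathcal A)\ge\frac12e^{-N^{1/4}}$.

Suppose that $\delta=u/(e_0N)\le1-\lambda$. For $J\in\mathcal A$, convexity gives $F((1-\delta)J)\le F(J)-u$. Therefore
$$e^{-S_N(b+u)}\ge\gamma\big((1-\delta)\mathcal A\big)=(1-\delta)^M\int_{\mathcal A}e^{(\delta-\delta^2/2)|J|^2}d\gamma .$$
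Since $\log(1-\delta)\ge-\delta-\delta^2/2-\delta^3$ for $\delta\le\frac12$, this implies
$$S_N(b+u)\le M\delta^2(1+\delta)+N^{1/4}\delta\sqrt M+N^{1/4}+\log2 .$$
We have $\delta\sqrt M\ge c\sqrt N$, because $u\ge1$ and $p\ge3$. The right side is thus $(1+\delta+o(1))M\delta^2$.

The first assertion follows with $\lambda=\frac12$. For the second, let $N\to\infty$, and then let $\lambda\uparrow1$ and $e_0\to\beta f'(\beta)$. This is allowed because the derivative of a differentiable convex function is continuous. ∎

*Proof of Theorem 1.* By (4.5), Proposition 4 applies with $b=\kappa\log N$. Since $S_N$ is nondecreasing,
$$S_N(x)\le Cx^2N^{p-2}\qquad(1\le x\le cN).\tag{5.2}$$
For $x\ge\kappa\log N$, the right side is at most $e^{C'x}$. Together with (4.2) and (4.5), this proves (i). Part (ii) follows from (5.1) and Proposition 4 with the same $b$.

For any $\beta>0$, the bound $\operatorname{Var}F\le C$ allows a negative constant $b$ in Proposition 4. With (5.1), this gives the "if" part of (iii).

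Conversely, suppose that $x\le B\log N$ along a subsequence, where $B>\kappa$. When $x\le\kappa\log N$, (4.5) gives $S_N(x)\le N^{1/4}=o(x^2/v_N)$. Otherwise, use Proposition 4 with $b=\kappa\log N$ and $u=\max\{1,x-b\}$. It gives
$$2v_NS_N(x)/x^2\le(1-\kappa/B)^2+o(1).$$
In both cases the ratio stays away from $1$. ∎

*Proof of Theorem 2.* The upper bound is (4.3). By convexity, $\Lambda(t)/t$ is nondecreasing. So (4.4) extends, with a smaller constant, to all $t\le N^{p-1}$.

Also, $\Lambda(t)\ge tx-S_N(x)$ for every $x$. Take $x=\epsilon tN^{2-p}$ with $\epsilon$ small. If $x\ge1$, then (5.2) gives $\Lambda(t)\ge ct^2N^{2-p}$. If $x<1$, this inequality already follows from the extension of (4.4). This proves the lower bound.

Now let $N^{p-2}\log N\ll t\ll N^{p-1}$. Taking $x=tv_N$ and using Theorem 1(iii), we get $\Lambda(t)\ge(1-o(1))t^2v_N/2$. On the other hand, (5.1) gives
$$e^{\Lambda(t)}\le e^{t(A\log N+1)}\Big(1+\int_0^\infty t\,e^{tu-(1-o(1))u^2/2v_N}\,du\Big)=e^{(1+o(1))t^2v_N/2}.$$
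This proves the last assertion. ∎

## 6. Summary and Conclusions

We have described the region in which the rate function of ref. [1] is infinite. Throughout the spin-glass phase, the lower tail of $\log Z$ is doubly exponential up to a deviation of order $\log N$. For $\log N\ll x\ll N$,
$$\Pr(\log Z\le\mathbb E\log Z-x)=\exp\left(-(1+o(1))\frac{x^2N^{p-2}}{p!\,\beta^2f'(\beta)^2}\right),$$
and the lower end of this range cannot be improved. In terms of the replica number, the constant branch of $\phi$ acquires a correction of order $N^{-1}\log(1+|n|)+|n|N^{1-p}$. Propositions 2 and 3 also give $c\le\operatorname{Var}\log Z\le C$, in agreement with the scale $1/N$ predicted in ref. [1] for the free energy per spin.

The two constants in the doubly exponential regime are not shown to coincide. In the random energy model, the rescaled partition function has a stable limit at low temperature [11]. If the tail of a stable law of index $n_m$ describes this whole regime, the exponent is $n_m/(1-n_m)$ and the crossover lies at $x\approx(p-2)\frac{1-n_m}{n_m}\log N$. We have not proved this. For $x$ proportional to $N$ we obtain only the order of $S_N(x)$, and zero temperature is not covered.

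## Appendix A: Proof of Proposition 1

Write $\rho=e^{-s}$ and call $s$ the lag. Let $P_s$ be the law of $(\sigma,\tau)$ under $\mathbb E\langle\cdot\rangle_\rho$. The case $\rho=0$ follows by continuity. We need two lemmas. The first adapts Eldan's use of Hargé's inequality [18].

**Lemma A1.** *If $4\beta^2e^{-s}r^p\le r^2$, then $P_s(R=r)\le Ce^{-cNr^4}$.*

The condition holds in each of the following cases:

- (a) $|r|\le\epsilon_0:=\min\{1,(4\beta^2)^{-1/(p-2)}\}$;
- (b) $s\ge s_0:=\max\{1,\log(4\beta^2)\}$;
- (c) $p$ is odd and $r<0$.

*Proof.* Let $\mathbf 1$ be the all-plus configuration. For an attainable value $r$, put
$$F_r=\log\sum_{\tau:\,R(\mathbf 1,\tau)=r}e^{X(\tau)} .$$
Let $\nu$ be the law of $(J,W)$ with density $2^NG_J(\mathbf 1)=2^Ne^{X(\mathbf 1)-F(J)}$ with respect to the Gaussian measure. This density is log-concave. By gauge symmetry,
$$P_s(R=r)=\mathbb E_\nu e^{g},\qquad g=F_r(J^\rho)-F(J^\rho)\le0,\qquad\mathbb E_\nu F(J^\rho)=\mathbb EF .$$

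By permutation symmetry, the barycenter of $\nu$ is $(\alpha\hat{\mathbf 1},0)$ for some $\alpha$. Here $a\alpha M=\mathbb E_\nu X(\mathbf 1)=\mathbb EU\in[0,D]$. A shift by this barycenter adds the constant $\rho\,\xi(r)\,\mathbb EU$ to the convex function $F_r(J^\rho)$. Thus (G1) gives
$$\mathbb E_\nu g\le\mathbb E(F_r-F)+\rho\,\xi(r)\,\mathbb EU .$$
By Jensen's inequality and $\mathbb EG_J(\tau)=2^{-N}$,
$$\mathbb E(F_r-F)\le\log\big(2^{-N}\#\{\tau:R(\mathbf 1,\tau)=r\}\big)\le-Nr^2/2 .$$
The hypothesis and (2.3) now yield $\mathbb E_\nu g\le-\frac38Nr^2+C_1$.

If $Nr^2<8C_1$, the lemma is trivial. Otherwise $\mathbb E_\nu g\le-Nr^2/4$. Since $g$ is $2\sqrt D$-Lipschitz, (G1) gives
$$\mathbb E_\nu e^g\le e^{-Nr^2/8}+\exp\big(-(Nr^2/8)^2/8D\big)\le2e^{-cNr^4}.\qquad∎$$

**Lemma A2.** *For fixed $\epsilon>0$ and all $s\ge0$, we have $P_s(|R|\ge\epsilon)\le Ce^{-cN\min(s,1)}$.*

The proof joins many short steps into a chain. Along the chain, the overlap with the starting point must either survive for a long lag or pass through the values excluded by Lemma A1(a). We follow it with barycenters of many replicas, a device familiar from Subag's work [19].

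*Proof.* Put $\theta_s(r)=P_s(R\ge r)$. It suffices to prove
$$\theta_s(r)\le Ce^{-cN\min(s,1)}\qquad(s\ge0)\tag{A.1}$$
for $r=\epsilon_0$. Indeed, the range $\epsilon\le|R|\le\epsilon_0$ is covered by case (a). Negative overlaps are covered by case (c) for odd $p$, and by the symmetry $\tau\mapsto-\tau$ for even $p$.

Fix an integer $K$ such that $\eta=1/K$ satisfies $6\sqrt\eta\le\epsilon_0/4$. The bound (A.1) is trivial for $r>1$. We show that, for $\epsilon_0\le r\le1$, its validity at $r+\eta$ implies its validity at $r$. Finitely many such steps reach $\epsilon_0$.

*Step 1: the chain.* Let $s\ge1/N$ and $L=2\lceil s_0/s\rceil$. Let $J_0,\dots,J_L$ be the stationary Gaussian Markov chain in which each $J_j$ is standard and consecutive terms have lag $s$. Given this chain, draw $\sigma_j^1,\dots,\sigma_j^K$ from the measure $\mathbb E_WG_{\rho J_j+\sqrt{1-\rho^2}W}$, all independently. Two distinct samples $\sigma_i^k,\sigma_j^l$ then have joint law $P_{(|i-j|+2)s}$. The states $\omega_j=(J_j,\sigma_j^1,\dots,\sigma_j^K)$ form a stationary reversible Markov chain.

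Call two states *linked* if both of the following hold:

- all $K^2$ overlaps between their samples are at least $r$;
- within each of the two states, all overlaps of distinct samples are less than $r+\eta$.

Let $\pi$ be the probability that $\omega_0$ and $\omega_1$ are linked. Given $J_0,J_1$, let $q$ be the probability that $R(\sigma_0^1,\sigma_1^1)\ge r$. Applying Jensen's inequality once for each family of samples, we see that the first condition has conditional probability at least $q^{K^2}$. Since $\mathbb Eq=\theta_{3s}(r)$, Jensen's inequality and a union bound give
$$\pi\ge\theta_{3s}(r)^{K^2}-K^2\theta_{2s}(r+\eta).\tag{A.2}$$

The operator $Tg(\omega_0)=\mathbb E[1_{\{\omega_0,\omega_1\text{ linked}\}}\,g(\omega_1)\mid\omega_0]$ is a self-adjoint contraction on $L^2$. Since $L$ is even, the spectral theorem and Jensen's inequality give
$$\Pr(\text{all }L\text{ consecutive pairs are linked})=(1,T^L1)\ge(1,T1)^L=\pi^L.\tag{A.3}$$
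This is the Blakley–Roy inequality [20].

*Step 2: geometry of a link.* Extend $R$ bilinearly to $\mathbb R^N$, and write $\|w\|^2=R(w,w)$. Let $\bar\sigma$ and $\bar\sigma'$ be the averages of the samples in two linked states. Both have squared norm at most $r+2\eta$, and $R(\bar\sigma,\bar\sigma')\ge r$. Hence
$$\|\bar\sigma-\bar\sigma'\|\le2\sqrt\eta,\qquad\|\bar\sigma\|^2\ge\frac{r^2}{r+2\eta}\ge r-2\eta.\tag{A.4}$$

Within one of these states, put $d_{kl}=R(\sigma^k,\sigma^l)-r-\eta$. Only the $K$ diagonal entries can be positive, and each is at most $1$. Therefore
$$K^{-2}\sum_{k,l}|d_{kl}|\le(r+\eta-\|\bar\sigma\|^2)+2\eta\le5\eta .$$
Let $\|w\|=1$. Take the signs of the numbers $R(w,\sigma^k-\bar\sigma)$ and subtract their average, obtaining numbers $b_k$. Then $\sum_kb_k=0$ and $|b_k|\le2$, so
$$\frac1K\sum_k|R(w,\sigma^k-\bar\sigma)|=R\Big(w,\frac1K\sum_kb_k\sigma^k\Big)\le\Big(K^{-2}\sum_{k,l}b_kb_ld_{kl}\Big)^{1/2}\le5\sqrt\eta.\tag{A.5}$$

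*Step 3: a linked chain is unlikely.* Suppose that all consecutive pairs are linked. Put $w=\sigma_0^1$ and $y_j=R(w,\bar\sigma_j)$ for $j\ge1$. Then $y_1\ge\epsilon_0$, and $|y_{j+1}-y_j|\le2\sqrt\eta$ by (A.4).

If $y_L\ge\epsilon_0/2$, then $R(w,\sigma_L^k)\ge\epsilon_0/2$ for some $k$, and this pair has lag at least $s_0$. If $y_L<\epsilon_0/2$, then some $j\ge1$ has $|y_j-\epsilon_0/2|\le\sqrt\eta$. By (A.5), some $k$ then has $R(w,\sigma_j^k)\in[\epsilon_0/4,3\epsilon_0/4]$.

By cases (b) and (a) of Lemma A1, the union of these events has probability at most $CLKNe^{-cN}$. Since $L\le CN$, (A.3) gives $\pi^L\le e^{-cN}$, and so $\pi\le e^{-cN\min(s,1)}$. By (A.2),
$$\theta_{3s}(r)\le\big(e^{-cN\min(s,1)}+K^2\theta_{2s}(r+\eta)\big)^{1/K^2}.$$
This proves (A.1) at $r$ for lags at least $3/N$. For smaller lags it holds after increasing $C$. ∎

We finish the proof of Proposition 1 by the cavity method [21]. Put
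$$k=4p,\qquad R^-=R-\sigma_N\tau_N/N,\qquad Q=|R|+2N^{-1/2}.$$
Let $\mathsf E_u$ be the disorder and Gibbs average in which the couplings with $N\in I$ have correlation $u\rho$ between the two systems, while all others have correlation $\rho$. Thus $\mathsf E_1=\mathbb E\langle\cdot\rangle_\rho$. By symmetry between the sites,
$$\mathsf E_1R^k=\mathsf E_1\sigma_N\tau_NR^{k-1}\le\mathsf E_1\sigma_N\tau_N(R^-)^{k-1}+\frac CN\mathsf E_1Q^{k-2}.\tag{A.6}$$

Gaussian interpolation gives, for any function $g$ of the two configurations,
$$\frac d{du}\mathsf E_ug=\rho\,\mathsf E_u\big[g(\sigma^1,\tau^1)(\zeta_{11}-\zeta_{12}-\zeta_{21}+\zeta_{22})\big],\qquad\zeta_{ij}=a^2\sum_{I\ni N}\hat\sigma^i_I\hat\tau^j_I.\tag{A.7}$$
By (2.2), $|\zeta_{ij}|\le CQ(\sigma^i,\tau^j)^{p-1}\le C$. Gronwall's inequality therefore shows that $\mathsf E_ug\le C\mathsf E_1g$ for $g\ge0$.

At $u=0$, a gauge transformation at site $N$ of the second system alone preserves the joint law. Hence $\mathsf E_0\sigma_N\tau_N(R^-)^{k-1}=0$. We integrate (A.7) for this function and use Hölder's inequality, noting that all pairs $(\sigma^i,\tau^j)$ have the same law. Then (A.6) yields
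$$\mathsf E_1Q^k\le CN^{-k/2}+\frac CN\mathsf E_1Q^{k-2}+C\,\mathsf E_1Q^{k+p-2}.$$

By Young's inequality, the middle term is at most $\frac14\mathsf E_1Q^k+CN^{-k/2}$. Since $p\ge3$, for a small fixed $\epsilon$ the last term is at most $\frac14\mathsf E_1Q^k+CP_s(|R|\ge\epsilon)$. Lemma A2 and the inequality $\min(s,1)\ge1-\rho$ complete the proof. ∎

## Appendix B: Proof of Proposition 3

Let $0\le t\le N^{1/10}$. Let $\mathbb E_t$ be the disorder average with weight $e^{-tF}/\mathbb Ee^{-tF}$, so that $\Lambda''(t)=\operatorname{Var}_tF$. By (4.3), the second moment of this weight is at most $e^{\Lambda(2t)}\le e^{N^{1/5}}$.

Each of the following events has unweighted probability at most $Ce^{-c\sqrt N}$:

- $U>(\beta f'(\beta)+\epsilon)N$, for fixed $\epsilon>0$, by (2.5);
- $\max_\sigma|X(\sigma)|>CN$, for $C$ large, by a union bound;
- $R(\sigma^1,\sigma^2)\le-N^{-1/8}$ when $p$ is odd, by Lemma A1(c) with $s=0$.

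By Hölder's inequality, these events contribute $o(1/N)$ to the weighted average of any variable whose unweighted fourth moment is polynomially bounded. We may therefore discard them below.

Gaussian integration by parts and (2.4) give
$$\mathbb E_tU=\mathbb E_t\big[\Delta F-t|\nabla F|^2\big]=D\big(1-(1+t)\mathbb E_t\langle\xi_{12}\rangle\big).$$
We have $U\ge0$ and $D\sim\beta^2N/2$, while $\beta f'(\beta)<\beta^2/2$ by (2.1). Taking $\epsilon$ small, we obtain
$$\frac c{1+t}\le\mathbb E_t\langle\xi_{12}\rangle\le\frac1{1+t}.\tag{B.1}$$
Outside the discarded events, (2.3) gives $\xi_{12}\ge-CN^{-3/8}$. Hence
$$\mathbb E_t\langle\xi_{12}^2\rangle\le\mathbb E_t\langle|\xi_{12}|\rangle\le\frac C{1+t}.\tag{B.2}$$

A second integration by parts, as in the derivation of the Ghirlanda–Guerra identities [13], gives
$$\mathbb E_t\langle X(\sigma^1)\xi_{12}\rangle=D\,\mathbb E_t\big\langle\xi_{12}\big(1+\xi_{12}-(2+t)\xi_{13}\big)\big\rangle .$$
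By (B.2) and the bound on $\max|X|$, the left side has modulus at most $CN/(1+t)$. Therefore
$$(2+t)\,\mathbb E_t\langle\xi_{12}\xi_{13}\rangle\le\frac C{1+t}.\tag{B.3}$$

The weighted law of $J$ has Lebesgue density proportional to $e^{-V}$, where $V=|J|^2/2+tF$. Let $\mathcal L=\Delta-\nabla V\cdot\nabla$. Integration by parts and the Cauchy–Schwarz inequality give
$$\big(\mathbb E_t|\nabla F|^2\big)^2=\big(\mathbb E_t[(F-\mathbb E_tF)\,\mathcal LF]\big)^2\le\operatorname{Var}_tF\cdot\mathbb E_t(\mathcal LF)^2.\tag{B.4}$$
The integrated Bochner identity reads
$$\mathbb E_t(\mathcal LF)^2=\mathbb E_t\big[\|\nabla^2F\|_{\rm HS}^2+|\nabla F|^2+t\,\nabla F\cdot\nabla^2F\,\nabla F\big].$$

As quadratic forms, $0\le\nabla^2F\le a^2\langle\hat\sigma\hat\sigma^{\mathsf T}\rangle$. Consequently,
$$\|\nabla^2F\|_{\rm HS}^2\le D^2\langle\xi_{12}^2\rangle,\qquad\nabla F\cdot\nabla^2F\,\nabla F\le D^2\langle\xi_{12}\xi_{13}\rangle .$$
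By (B.1)–(B.3), we have $\mathbb E_t(\mathcal LF)^2\le CN^2/(1+t)$ and $\mathbb E_t|\nabla F|^2\ge cN/(1+t)$. Substitution in (B.4) gives $\operatorname{Var}_tF\ge c/(1+t)$. ∎
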